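\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Inv}{Inv}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\thepart}{\Alph{part}}

\newtheorem{maintheo}{Theorem}
\newtheorem{propalpha}{Proposition}
\renewcommand{\thepropalpha}{\Alph{propalpha}}
\newtheorem*{coro*}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{rema*}{Remark}

\begin{document}
\sloppy

\title{Minimal maps on manifolds with positive first Betti number}
\author{Claude}
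\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a compact connected smooth manifold of dimension at least three, with or without boundary, carries a uniquely ergodic minimal continuous map as soon as its first Betti number is positive. Many of these manifolds carry no minimal homeomorphism. As a consequence, every manifold of dimension at least three has a self-map with a proper minimal set whose interior is not empty; this solves a problem of Kolyada, Snoha and Trofimchuk. We also determine which closed orientable smooth four-manifolds, and which compact three-manifolds with boundary, carry a minimal map. The proof adapts the device by which B\'eguin, Crovisier and Le~Roux make a factor map open: rarely visited sets are put aside and used to fill up the fibres.
\end{abstract}

\small
\paragraph{AMS classification}
37B05 (Minimality and related properties),
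37A05 (Measure-preserving transformations),
57R70 (Critical points).
\normalsize

\section*{Introduction}

One of the basic problems of topological dynamics is to decide which compact spaces carry a minimal system. For continuous maps, invertible or not, of compact connected manifolds, the known results are of two kinds.
\begin{itemize}
\item[--] On surfaces there are strong restrictions. Blokh, Oversteegen and Tymchatyn proved that only the torus and the Klein bottle carry minimal maps, and that these maps have connected point preimages (\cite{BOT}). Kolyada, Snoha and Trofimchuk proved that a minimal set is either the whole surface or nowhere dense (\cite{KST08}).
\item[--] In higher dimensions there are constructions. Closed manifolds with a locally free circle action carry minimal diffeomorphisms (\cite{FatHer}). Minimal systems extend to minimal skew-products whose fibre is a closed manifold (\cite{GlaWei,DirMal}). From dimension two on, a manifold with a minimal homeomorphism also has a non-invertible minimal map (\cite{BorKoz}).
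\end{itemize}
A compact manifold with a minimal \emph{homeomorphism} has no boundary, since the boundary would be invariant, and its Euler characteristic vanishes, since otherwise there would be a periodic point (\cite{Fuller}). Some continua carry minimal maps but no minimal homeomorphism (\cite{BKS}); to our knowledge no such manifold was known. The question studied here is: \emph{do the restrictions found on surfaces survive in higher dimensions?} It turns out that they all fail from dimension three on.

\begin{maintheo}\label{theo.main}
Let $M$ be a compact connected smooth manifold, with or without boundary. Assume that
\begin{itemize}
\item[--] the dimension of $M$ is at least three;
\item[--] the first Betti number $b_1(M)=\dim H_1(M,\QQ)$ is positive.
\end{itemize}
Then there exists a uniquely ergodic minimal continuous map $f:M\to M$.
\end{maintheo}

We use the following terminology. A \emph{minimal set} of a continuous map $f$ is a non-empty compact set $X$ with $f(X)\subset X$ in which every forward orbit is dense. It is \emph{proper} if it is not the whole space, and $f$ is \emph{minimal} if the whole space is a minimal set. We denote by $\Inv(f)$ the set of $f$-invariant Borel probability measures; $f$ is \emph{uniquely ergodic} if this set has exactly one element.

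Theorem~\ref{theo.main} applies for instance to the solid torus, and to the product of two closed surfaces of genus two, whose Euler characteristic is $4$. Neither of them carries a minimal homeomorphism.

Kolyada, Snoha and Trofimchuk left open the problem of whether proper minimal sets must be nowhere dense on compact connected manifolds of dimension greater than two (see~\cite{KST08} and the introduction of~\cite{KST14}). The answer is negative on every such manifold.

\begin{maintheo}\label{theo.interior}
Every topological manifold of dimension at least three admits a continuous self-map having a proper minimal set with non-empty interior.
\end{maintheo}

Together with the Lefschetz formula, theorem~\ref{theo.main} also settles the existence problem for two whole classes of manifolds.

\begin{coro*}
Let $M$ be a compact connected smooth manifold which is either closed, orientable and of dimension four, or of dimension three with non-empty boundary. Then $M$ carries a minimal map if and only if $b_1(M)>0$.
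\end{coro*}

The map of theorem~\ref{theo.main} is an extension of an irrational rotation of the circle. The construction works over any infinite minimal homeomorphism, and this gives further examples.

\begin{maintheo}\label{theo.other}
The following spaces carry minimal maps:
\begin{itemize}
\item[--] every product $B\times F$, where $B$ is an infinite compact metric space with a minimal homeomorphism, and $F$ is a compact connected topological manifold of dimension at least two, with or without boundary;
\item[--] a closed simply connected six-manifold with Euler characteristic $2$.
\end{itemize}
\end{maintheo}

We do not obtain a classification in all dimensions. For example, our method leaves the following questions unanswered for compact connected manifolds of dimension at least three:
\begin{itemize}
\item[--] does the existence of a minimal map depend only on the homotopy type?
\item[--] does it follow from the existence of a retraction onto an odd-dimensional sphere?
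\end{itemize}

The main idea comes from the proof of the fibred Jewett-Krieger theorem by B\'eguin, Crovisier and Le~Roux (\cite{BCL}, section~2). These authors need two properties that work against each other. All orbits must have the same statistics, which is achieved by copying a few good orbits over the bad ones. The fibres of a factor map must also be ``full'', which the copying destroys. They reconcile the two by reserving small sets, disjoint from many of their iterates, on which they paint whatever is missing from the fibres. No orbit visits these sets often enough for the statistics to change.

We apply this scheme to continuous maps instead of partitions. The copying becomes the collapse of each fibre to a point, and the painting becomes the stretching of a tiny ball along a path. The new difficulty is that the control of the statistics has to survive later perturbations. We obtain it by placing the reserved sets outside the image of the map, and arranging them in a tower which can only be entered from the bottom. As in the last part of~\cite{BCL}, the invariant measure of the limit map sits on a measurable graph. None of the theorems of~\cite{BCL} is needed in the proofs.

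\paragraph{Organisation of the paper}
The next section deduces all the above statements from two propositions. The first one builds minimal extensions and is proved in part~\ref{A}. The second one, proved in part~\ref{B}, provides a suitable map from $M$ to the circle.

\section*{From minimal extensions to minimal maps on manifolds}

A closed manifold with non-zero Euler characteristic is not a fibre bundle over the circle, so we have to allow some singularities.

\begin{defi}
Let $\phi:M\to B$ be a continuous map between compact metric spaces, and $d\geq 2$ an integer. A \emph{box} is an open set $O\subset M$ identified with a product $J\times\RR^d$, where $J$ is open in $B$, by a homeomorphism under which $\phi$ becomes the first projection.

The map $\phi$ is \emph{admissible} if, for some $d\geq 2$, there is a dense open set $\Omega\subset M$, with fibres $\Omega_b:=\Omega\cap\phi^{-1}(b)$, having the following properties.
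\begin{itemize}
\item[(A1)] The set $\Omega$ is a union of boxes.
\item[(A2)] Every $\Omega_b$ is connected, and $\phi$ has a continuous section $\sigma:B\to\Omega$.
\item[(A3)] For every $\eta>0$ there is a compact set $L\subset\Omega$ such that every point of $\Omega$ is joined to $L$ by a vertical path of diameter less than $\eta$.
\end{itemize}
Here a path is \emph{vertical} if it is contained in a single $\Omega_b$.
\end{defi}

\begin{propalpha}\label{prop.extension}
Suppose that we are given
\begin{itemize}
\item[--] a minimal homeomorphism $g$ of an infinite compact metric space $B$;
\item[--] an admissible map $\phi:M\to B$.
\end{itemize}
Then there exists a minimal continuous map $f:M\to M$ such that $\phi\circ f=g\circ\phi$. Furthermore,
\begin{itemize}
\item[--] all the $f$-invariant measures are carried by the image of one Borel section of $\phi$; in particular $f$ is uniquely ergodic if $g$ is;
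\item[--] $f$ is a uniform limit of maps homotopic to $\sigma\circ g\circ\phi$.
\end{itemize}
\end{propalpha}

\begin{propalpha}\label{prop.circle}
Under the hypotheses of theorem~\ref{theo.main}, there exists an admissible map $\phi:M\to\SS^1$.
\end{propalpha}

\subsection*{Proofs of the theorems (assuming propositions~\ref{prop.extension} and~\ref{prop.circle})}

Theorem~\ref{theo.main} follows from the two propositions, with $g$ an irrational rotation.

\begin{proof}[Proof of theorem~\ref{theo.interior}]
In the given manifold, of dimension $n\geq 3$, choose a closed $n$-ball $D$ and a copy $X$ of $\SS^1\times\DD^{n-1}$ in its interior. Theorem~\ref{theo.main} gives a minimal map $X\to X$. By Tietze's theorem it extends to a continuous map from the whole manifold to $D$. The set $X$ is a proper minimal set of this extension, and its interior is not empty.
\end{proof}

\begin{proof}[Proof of the corollary]
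The condition is sufficient by theorem~\ref{theo.main}; its necessity is classical. If $b_1(M)=0$ then in both cases the rational homology of $M$ vanishes in all odd degrees. For a continuous map $f$, the Lefschetz number of $f^k$ is therefore $\sum m_\zeta\,\zeta^k$, where $\zeta$ runs over the distinct non-zero eigenvalues of $f$ in homology and $m_\zeta>0$ is the multiplicity. The sum is not empty, because of the eigenvalue $1$ in degree zero. By the Vandermonde determinant it cannot vanish for every $k\geq1$. So $f$ has a periodic point and is not minimal.
\end{proof}

\begin{proof}[Proof of theorem~\ref{theo.other}]
The projection $B\times F\to B$ is admissible with $\Omega=B\times(F\setminus\partial F)$, property (A3) being given by a collar of $\partial F$. Hence the first item follows from proposition~\ref{prop.extension}.

For the second one, let $W$ be the complex projective plane minus two open balls. It carries a Morse function $h:W\to[0,1]$, equal to $0$ and $1$ on the two boundary spheres, with a single critical point $c$, of index $2$. Write
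$$
M=(\DD^3\times\SS^3)\cup(\SS^2\times W)\cup(\DD^3\times\SS^3),
\qquad
\SS^3=\DD^3\cup(\SS^2\times[0,1])\cup\DD^3 .
$$
The closed manifold $M$ is simply connected by van Kampen's theorem, and $\chi(M)=2\chi(W)=2$. Define $\phi:M\to\SS^3$ as the first projection on the two outer pieces, and as $\mathrm{Id}\times h$ on the middle one. Let $\Omega=M\setminus(\SS^2\times\{c\})$. Property (A1) is clear. Each $\Omega_b$ is a three-sphere or the complement of a circle in a three-sphere, and a gradient line of $h$ joining the two boundary spheres provides a section; this is (A2). Property (A3) follows from the Morse normal form, as explained in step~III of part~\ref{B}. Since $\SS^3$ has a minimal diffeomorphism (\cite{FatHer}), proposition~\ref{prop.extension} applies.
\end{proof}

\begin{rema*}
The connectedness of point preimages also fails in dimension three. Indeed, let $f$ be a surjective self-map of $\TT^3$ with connected point preimages. If $u:\TT^3\to\SS^1$ is such that $u\circ f$ lifts to a real function, then this lift is constant on the point preimages, so $u$ lifts too. Thus $f$ is injective on $H^1(\TT^3,\ZZ)$. But the minimal map that we construct on $\TT^3$ is homotopic to a map which factors through the circle.
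\end{rema*}

\part{Minimal extensions}\label{A}

Throughout this part we assume the hypotheses of proposition~\ref{prop.extension}. Note that $g$ has no periodic point. We write $\dist$ for the distance on $M$ and for the uniform distance between maps. All boxes are taken inside $\Omega$; they form a basis of its topology. A \emph{local section} is a continuous section of $\phi$, with values in $\Omega$, defined on an open subset of $B$.

\section{Strategy}

We will obtain $f$ as a limit of maps which are very far from minimal: each of them sends the whole space onto the image of a section in finitely many steps.

\begin{defi}
A compact set $E\subset\Omega$ is \emph{thin} if $E\cap\Omega_b$ is nowhere dense in $\Omega_b$ for every $b$. A continuous map $f:M\to\Omega$ is \emph{fibred} if $\phi\circ f=g\circ\phi$. It is a \emph{model} if moreover
\begin{enumerate}
\item the set $f(M)$ is thin;
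\item some iterate $f^N$ is constant on each fibre $\phi^{-1}(b)$.
\end{enumerate}
\end{defi}

For a model $f$, the section $\lambda=f^N\circ\sigma\circ g^{-N}$ is the only one satisfying $f\circ\lambda=\lambda\circ g$. We call $\Lambda=\lambda(B)=f^N(M)$ the \emph{core} of $f$. It satisfies $f(\Lambda)=\Lambda$ and carries all the invariant measures.

For two points $x,y$ of the same $\Omega_b$, let $\rho(x,y)$ be the infimum of the diameters of the vertical paths from $x$ to $y$; for points in different fibres we set $\rho(x,y)=\infty$. Then $\rho$ satisfies the triangle inequality, and $\rho\geq\dist$. The next notion plays the role of the fullness of~\cite{BCL}.

\begin{defi}
A \emph{$\delta$-chain} for a model $f$ is a sequence $x_0,\dots,x_m$ in $\Omega$, with $m\geq1$, such that $\rho(f(x_i),x_{i+1})<\delta$ for every $i<m$. The model is \emph{$\delta$-full} if every point of $\Omega$ is the end of a $\delta$-chain which starts in the core.
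\end{defi}

Fullness allows us to lead the core wherever we want.

\begin{lemma}\label{lem.core}
Let $f$ be a $\delta$-full model and $U\subset M$ a non-empty open set. Then there exists a $2\delta$-full model $\hat f$, homotopic to $f$, such that $\dist(f,\hat f)\leq\delta$ and the core of $\hat f$ meets $U$.
\end{lemma}

The main point is to improve the fullness while keeping control of the invariant measures. We endow the probability measures on $M$ with the weak-$*$ topology.

\begin{lemma}\label{lem.fill}
Let $f$ be a $\delta$-full model, and $\cV$ an open set of probability measures containing $\Inv(f)$. Then there exists $\kappa>0$ with the following property. For every $\eta>0$ there is a model $f'$, homotopic to $f$, such that
\begin{enumerate}
\item $\dist(f,f')\leq5\delta$;
\item $f'$ is $\eta$-full;
\item $\Inv(h)\subset\cV$ for every continuous map $h:M\to M$ with $\dist(h,f')<\kappa$.
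\end{enumerate}
\end{lemma}

The order of the quantifiers is essential. The perturbations which come after $f'$ will have a total size comparable to $\eta$. Since $\kappa$ does not depend on $\eta$, this size can be made smaller than $\kappa$.

\section{Three elementary constructions}

The first construction spreads a vertical path over the neighbouring fibres.

\begin{fact}\label{fact.path}
Let $s_0,s_1$ be local sections defined near $b_0$, let $\gamma$ be a vertical path from $s_0(b_0)$ to $s_1(b_0)$, and let $V\subset\Omega$ be an open neighbourhood of $\gamma$. Then there exist a compact neighbourhood $C$ of $b_0$ and a continuous map $\Gamma:C\times[0,1]\to V$ with thin image such that, for each $b\in C$, the path $\Gamma(b,\cdot)$ is vertical and goes from $s_0(b)$ to $s_1(b)$.
\end{fact}

\begin{proof}
Cut $\gamma$ into finitely many pieces, each lying in a box contained in $V$. Choose local sections through the cutting points, using $s_0$ and $s_1$ at the two ends. Over a small compact neighbourhood of $b_0$, two consecutive sections lie in a common box, and we join them by straight segments in the coordinates of this box. Since $d\geq2$, a finite union of such segments is nowhere dense in a fibre.
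\end{proof}

It follows that the condition $\rho(x,y)<\delta$ is open among the pairs of points of $\Omega$ lying in a common fibre. For a fibred map $f$ and a set $A\subset\Omega$, let
$$
S_\delta(A)=\{y\in\Omega\ :\ \rho(f(x),y)<\delta\mbox{ for some }x\in A\}.
$$
Then \emph{$S_\delta(A)$ is open whenever $A$ is a union of images of local sections}, for instance when $A$ is open or is the core of a model.

A \emph{plaque} of a box $J\times\RR^d$ is a set $C\times\{z\}$, where the \emph{basis} $C\subset J$ is compact. Plaques are thin, and finite unions of thin sets are thin. The second construction will be used to choose the reserved sets.

\begin{fact}\label{fact.plaques}
Let $E$ be a thin set, $O_1,\dots,O_r$ some boxes, and $C_i\subset\phi(O_i)$ some compact sets. Then one can choose finitely many plaques of each $O_i$, the interiors of whose bases cover $C_i$, in such a way that all the chosen plaques are pairwise disjoint and disjoint from $E$.
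\end{fact}

\begin{proof}
We treat the boxes one after the other, each time adding to $E$ the plaques already chosen; so we may assume $r=1$. As $E$ is thin, every $b\in C_1$ has a compact neighbourhood $C_b$ for which there is an open ball $D_b\subset\RR^d$ with $C_b\times D_b\subset O_1\setminus E$. Keep finitely many $C_b$ whose interiors cover $C_1$, and pick pairwise distinct points $z_b\in D_b$. The plaques $C_b\times\{z_b\}$ are as required.
\end{proof}

The third construction stretches a small neighbourhood of a plaque along a family of paths. We call it \emph{grafting}.

\begin{fact}\label{fact.graft}
Let $f$ be a fibred map, $C\times\{z\}$ a plaque of a box $O=J\times\RR^d$, and $Z\subset O$ a neighbourhood of this plaque. Let $\Gamma:J\times[0,1]\to\Omega$ be a continuous map such that each $\Gamma(b,\cdot)$ is a vertical path starting at $f(b,z)$. Then there exists a fibred map $f'$ such that
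\begin{itemize}
\item[--] $f'=f$ outside $Z$, and $f'$ is homotopic to $f$ by a homotopy supported in $Z$;
\item[--] $f'(b,z)=\Gamma(b,1)$ for every $b\in C$;
\item[--] $f'(\{b\}\times\RR^d)\subset f(\{b\}\times\RR^d)\cup\Gamma(\{b\}\times[0,1])$ for every $b\in J$.
\end{itemize}
\end{fact}

\begin{proof}
Choose $r>0$ and a continuous function $\theta:J\to[0,1]$ with compact support, equal to $1$ on $C$, such that $Z$ contains every $(b,x)$ with $b$ in the support of $\theta$ and $|x-z|\leq2r$. When $\theta(b)>0$, put $u=|x-z|/(r\theta(b))$ and
$$
f'(b,x)=
\begin{cases}
\Gamma\big(b,\theta(b)(1-u)\big) & \mbox{if } u\leq1,\\
f\big(b,z+(u-1)(x-z)\big) & \mbox{if } 1\leq u\leq2.
\end{cases}
$$
Everywhere else put $f'=f$. The formulae agree for $u=1$ and $u=2$. Near a point $(b,z)$ with $\theta(b)=0$ they all give values close to $f(b,z)$, so $f'$ is continuous. Replacing $\theta$ by $t\theta$, with $t\in[0,1]$, gives the homotopy.
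\end{proof}

The families $\Gamma$ will come from fact~\ref{fact.path}, applied with $s_0(g(b))=f(b,0)$. We will always index them by the source point $b$, so that $\Gamma(b,\cdot)$ lies in $\Omega_{g(b)}$.

\section{Moving the core (proof of lemma~\ref{lem.core})}

Let $N$, $\lambda$ and $\Lambda$ be associated with $f$. Since $\Omega$ is dense, there is a $\delta$-chain $x_0,\dots,x_m$ with $x_0\in\Lambda$ and $x_m\in U$. Since $g$ has no periodic point, $\phi(x_0)$ has an open neighbourhood $J$ whose iterates $g^i(J)$, for $-N\leq i\leq m$, are pairwise disjoint.

For each $0\leq i<m$, take a vertical path from $f(x_i)$ to $x_{i+1}$ with an open neighbourhood $V_i\subset\Omega$ of diameter less than $\delta$. Take a box $O_i\subset\phi^{-1}(g^i(J))$ in which $x_i$ has second coordinate $0$. We choose it so small that $f(O_i)\subset V_i$, and that fact~\ref{fact.path} provides a family of vertical paths in $V_i$, indexed by $b\in\phi(O_i)$, from $f(b,0)$ to a local section through $x_{i+1}$. We graft this family at the plaque $\{x_i\}$. The boxes are pairwise disjoint, so the $m$ graftings together define a fibred map $\hat f$, homotopic to $f$, with thin image. It satisfies
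$$
\hat f(x_i)=x_{i+1}\quad(0\leq i<m),
\qquad
\rho(f(x),\hat f(x))<\delta\quad(x\in M).
$$

The maps $\hat f$ and $f$ coincide over $g^{-N}(J),\dots,g^{-1}(J)$. Hence $\hat f^N=f^N$ over $g^{-N}(J)$. Every forward orbit of $g$ enters this open set within a bounded time, so some iterate of $\hat f$ is constant on each fibre. Thus $\hat f$ is a model. The same equality shows that its core coincides with $\Lambda$ over $J$. This core therefore contains $x_0$, and then also $x_m\in U$.

Finally, every $\delta$-chain for $f$ is a $2\delta$-chain for $\hat f$. By minimality of $g$, a $\delta$-chain for $f$ which starts in $\Lambda$ can be extended backwards along an $f$-orbit in $\Lambda$ until it starts over $J$, hence in the core of $\hat f$. So $\hat f$ is $2\delta$-full. \qed

\section{Filling up the fibres (proof of lemma~\ref{lem.fill})}

Let again $N$, $\lambda$ and $\Lambda$ be associated with $f$. There are three steps. The first one, which does not involve $\eta$, builds the tower of reserved sets and fixes $\kappa$. The second one modifies $f$ in the tower and near the core. The third one checks the conclusions.

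\subsubsection*{Step I: the reserved tower}

\paragraph{I.a. Choice of $\epsilon$.---}
There exists $\epsilon\in(0,\delta)$ such that, for every continuous map $h:M\to M$ and every $\nu\in\Inv(h)$,
\begin{equation}\label{e.eps}
\nu\{x:\dist(h(x),f(x))>6\epsilon\}\leq\epsilon
\quad\Longrightarrow\quad\nu\in\cV .
\end{equation}
Otherwise we could let $\epsilon$ tend to $0$ and get maps $h_k$ and measures $\nu_k\in\Inv(h_k)\setminus\cV$ such that, for each continuous function $\psi$,
$$
\int(\psi\circ f-\psi)\,d\nu_k=\int(\psi\circ f-\psi\circ h_k)\,d\nu_k\longrightarrow0 .
$$
A limit point of $(\nu_k)$ would then be $f$-invariant and outside $\cV$.

\paragraph{I.b. Choice of the height.---}
Let $L_0$ be a compact set given by (A3) for the number $\delta$. The open sets $S_\delta(\Lambda)$, $S_\delta^2(\Lambda)$, \dots\ increase, because $\Lambda\subset S_\delta(\Lambda)$. They cover $\Omega$, because $f$ is $\delta$-full. So $L_0\subset S_\delta^q(\Lambda)$ for some $q\geq1$. Choose an integer $T\geq q/\epsilon$, and put
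$$
m=T+q-1,\qquad
\delta_j=\epsilon\ \mbox{ for }1\leq j\leq T,\qquad
\delta_j=\delta\ \mbox{ for }T<j\leq m+1 .
$$
Let $R_0=\Lambda$ and $R_j=S_{\delta_j}(R_{j-1})$. The sets $R_1,\dots,R_{m+1}$ are open. Since $R_T$ contains $\Lambda$, we have $L_0\subset R_{m+1}$.

\paragraph{I.c. Choice of the plaques.---}
If $K$ is a finite union of plaques, we denote by $K^\circ$ the set obtained by replacing the basis of each plaque by its interior. We also put $K_0^\circ=\Lambda$ and $K_{m+1}=L_0$. Let us construct, in decreasing order, finite unions of plaques $K_m,\dots,K_1$ with $K_j\subset R_j$, such that all the plaques involved are pairwise disjoint and disjoint from $f(M)$, and
\begin{equation}\label{e.plaques}
K_{j+1}\subset S_{\delta_{j+1}}(K_j^\circ)\qquad(0\leq j\leq m).
\end{equation}

Assume that $K_{j+1}\subset R_{j+1}$ is known, with $j\geq1$. For every $y\in K_{j+1}$ there are a box $O\subset R_j$ and a compact neighbourhood $V$ of $y$, with $\phi(V)\subset g(\phi(O))$, such that $\rho(f(x),y')<\delta_{j+1}$ whenever $x\in O$ and $y'\in V$ satisfy $\phi(y')=g(\phi(x))$. Finitely many of these sets $V$ cover $K_{j+1}$. We apply fact~\ref{fact.plaques} to the corresponding boxes $O$ and compact sets $g^{-1}(\phi(V))$, taking for $E$ the union of $f(M)$ and of the plaques of $K_m,\dots,K_{j+1}$ (there are none if $j=m$). This gives $K_j$. For $j=0$, the inclusion~\eqref{e.plaques} is just $K_1\subset R_1$.

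\paragraph{I.d. Choice of the floors and of $\kappa$.---}
We enlarge each plaque to a compact neighbourhood of the form $C'\times D$ in its box, where $D$ is a closed round ball. We call it a \emph{tube}, and denote by $N_j$ the union of the tubes around $K_j$. The right-hand side of~\eqref{e.plaques} is open, so for small enough tubes the following holds:
\begin{itemize}
\item[--] all the tubes are pairwise disjoint and disjoint from $f(M)$;
\item[--] the slices $\{b\}\times D$ of the tubes have diameter less than $\epsilon$;
\item[--] $N_j\subset S_{\delta_j}(K_{j-1}^\circ)$ for $1\leq j\leq m$.
\end{itemize}
For $1\leq j\leq m$, let $P_j$ be a compact neighbourhood of $K_j$ contained in the interior of $N_j$. These are the floors of the tower. We choose $\kappa\in(0,\epsilon)$ smaller than the distance from $P_j$ to $M\setminus N_j$, for every $j$.

\paragraph{I.e. Choice of the paths.---}
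Define the \emph{level} of a point $y\in\Omega$ to be $j$ if $y\in N_j$, and $m+1$ if $y$ lies in no tube.

\begin{fact}\label{fact.avoid}
For every point $y\in\Omega$ of level $\ell$, there exist $x_y\in K_{\ell-1}^\circ$ and a vertical path $\gamma_y$ from $f(x_y)$ to $y$, of diameter less than $4\delta_\ell$, which avoids $N_i$ for every $i\neq\ell$.
\end{fact}

\begin{proof}
There are $x_y\in K^\circ_{\ell-1}$ and a vertical path from $f(x_y)$ to $y$ of diameter less than $2\delta_\ell$. For $\ell\leq m$ this comes from I.d. For $\ell=m+1$ we first join $y$ to $L_0$ and then use~\eqref{e.plaques}.

The sets $N_i$ with $i\neq\ell$ meet the fibre of $y$ in finitely many disjoint closed balls of diameter less than $\epsilon$. These balls contain neither $y$ nor the point $f(x_y)\in f(M)$. Enlarge each of them slightly in its box, keeping these properties. For each enlarged ball in turn, if the path meets it, replace the part between the first and the last visit by a path in the boundary sphere. This sphere is connected because $d\geq2$. The final path avoids the original balls and stays within $\epsilon$ of the initial path. Its diameter is less than $2\delta_\ell+2\epsilon\leq4\delta_\ell$.
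\end{proof}

\subsubsection*{Step II: construction of the map $f'$}

We now fix $\eta>0$. Let $L$ be a compact set given by (A3) for the number $\eta/2$.

\paragraph{II.a. Sources and targets.---}
Let $y\in\Omega$ be a point of level $\ell$. We choose a box $O_y=J_y\times\RR^d$, in which $x_y$ has second coordinate $0$, so small that:
\begin{itemize}
\item[(i)] $\diam f(O_y)<\epsilon$;
\item[(ii)] if $\ell\geq2$ then $O_y\subset P_{\ell-1}$; if $\ell=1$ then $\rho(\lambda(\phi(x)),x)<\eta$ for every $x\in O_y$;
\item[(iii)] there is a continuous family $\Gamma_y$ of vertical paths, indexed by $b\in J_y$, from $f(b,0)$ to a local section through $y$, which is contained in a thin set $E_y$ of diameter less than $4\delta_\ell$ avoiding $N_i$ for every $i\neq\ell$.
\end{itemize}
The last item is obtained by applying fact~\ref{fact.path} to $\gamma_y$. We then choose a compact neighbourhood $V_y\subset\Omega$ of $y$ such that
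\begin{itemize}
\item[(iv)] $\phi(V_y)\subset g(J_y)$, and $\rho(\Gamma_y(b,1),y')<\eta/2$ for every $b\in J_y$ and $y'\in V_y\cap\Omega_{g(b)}$.
\end{itemize}
By compactness there is a finite set $Y\subset\Omega$ such that
\begin{equation}\label{e.cover}
L\subset\bigcup_{y\in Y}V_y,
\qquad
N_j\subset\bigcup_{y\in Y\cap N_j}V_y\quad(1\leq j\leq m).
\end{equation}

\paragraph{II.b. Grafting.---}
The set $E=f(M)\cup\bigcup_{y\in Y}E_y$ is thin. Fact~\ref{fact.plaques} provides finitely many plaques of each box $O_y$, $y\in Y$, whose bases cover $g^{-1}(\phi(V_y))$. All these plaques are pairwise disjoint and disjoint from $E$. We surround them by neighbourhoods, inside their respective boxes, which are still pairwise disjoint and disjoint from $E$.

At each such plaque $C\times\{z\}$ of $O_y$ we graft, with support in the chosen neighbourhood, the family of paths obtained by following first $s\mapsto f(b,(1-s)z)$ and then $\Gamma_y(b,\cdot)$. Observe that the first half of these paths lies in $f(O_y)$, so it adds nothing to the image. Since the supports are disjoint, all these modifications of $f$ define together a fibred map $f'$ homotopic to $f$. If $f'(x)\neq f(x)$, then there is $y\in Y$ such that
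\begin{equation}\label{e.values}
x\in O_y\qquad\mbox{and}\qquad f'(x)\in f(O_y)\cup E_y .
\end{equation}

\subsubsection*{Step III: verifications}

\paragraph{III.a. The map $f'$ is a model.---}
By~\eqref{e.values} we have $f'(M)\subset E$, so $f'(M)$ is thin. Moreover $f'=f$ on $E$ and $f(E)\subset E$. Hence $(f')^{N+1}=f^N\circ f'$ is constant on each fibre. Since $\Lambda\subset E$, the core of $f'$ is still $\Lambda$.

\paragraph{III.b. Size of the modification.---}
If $y$ has level $\ell$, the sets $f(O_y)$ and $E_y$ intersect, and their union has diameter less than $\epsilon+4\delta_\ell\leq5\delta_\ell$. By~\eqref{e.values} this gives $\dist(f,f')\leq5\delta$, which is conclusion~1. If $\ell\leq T$ then $\delta_\ell=\epsilon$, and if $\ell>T$ then $O_y\subset P_{\ell-1}$. So we also get
\begin{equation}\label{e.small}
\dist(f(x),f'(x))\leq5\epsilon\qquad\mbox{for every }x\notin P_T\cup\dots\cup P_m .
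\end{equation}

\paragraph{III.c. Fullness.---}
Say that a point is \emph{reached} if it is the end of an $\eta$-chain for $f'$ starting in $\Lambda$. Let $y\in Y$, and suppose that all the points of $O_y$ are reached. For $y'\in V_y\cap\Omega_{g(b)}$, one of the plaques chosen in $O_y$ contains a point $(b,z)$, and $f'(b,z)=\Gamma_y(b,1)$. By (iv), every point at $\rho$-distance less than $\eta/2$ from $V_y$ is therefore reached.

If $y$ has level $1$, then all the points of $O_y$ are reached, by (ii) and because $f'(\Lambda)=\Lambda$. By~\eqref{e.cover} all the points of $N_1$ are reached. If all the points of $N_j$ are reached, then by (ii) so are those of $O_y$ for every $y\in Y$ of level $j+1$, and thus those of $N_{j+1}$ when $j<m$. By induction, the points of $O_y$ are reached for every $y\in Y$. So every point at $\rho$-distance less than $\eta/2$ from $L$ is reached, and this is the whole of $\Omega$. This proves conclusion~2.

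\paragraph{III.d. Invariant measures.---}
Let $h:M\to M$ be continuous with $\dist(h,f')<\kappa$. We claim that
\begin{equation}\label{e.tower}
h^{-1}(P_j)\subset P_{j-1}\qquad(2\leq j\leq m).
\end{equation}
Indeed, if $h(x)\in P_j$ then $f'(x)\in N_j$, by the choice of $\kappa$. In particular $f'(x)\notin f(M)$. By~\eqref{e.values} there is $y\in Y$ with $x\in O_y$ and $f'(x)\in E_y$. By (iii) the level of $y$ is $j$, and by (ii) we get $x\in P_{j-1}$.

Let $\nu\in\Inv(h)$. By~\eqref{e.tower} we have $\nu(P_1)\geq\nu(P_2)\geq\dots\geq\nu(P_m)$. The floors are pairwise disjoint, so $\nu(P_j)\leq1/j$, and
$$
\nu(P_T\cup\dots\cup P_m)\leq\frac qT\leq\epsilon .
$$
Outside this set $\dist(h(x),f(x))\leq6\epsilon$, by~\eqref{e.small} and because $\kappa<\epsilon$. Now~\eqref{e.eps} gives $\nu\in\cV$. This is conclusion~3, and lemma~\ref{lem.fill} is proved. \qed

\section{Proof of proposition~\ref{prop.extension}}

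Let $(U_k)_{k\geq0}$ be a basis of non-empty open sets of $M$. We construct by induction positive numbers $\delta_k$ and $\delta_k$-full models $f_k$. We start with the model $f_0=\sigma\circ g\circ\phi$ and any $\delta_0>\diam M$. It is $\delta_0$-full because each $\Omega_b$ is a connected manifold, hence path-connected.

Suppose that $f_k$ and $\delta_k$ are known. Lemma~\ref{lem.core} gives a $2\delta_k$-full model $\hat f_k$, with $\dist(f_k,\hat f_k)\leq\delta_k$, whose core $\lambda_k(B)$ meets $U_k$. Consider the open set of probability measures
$$
\cV_k=\Big\{\nu\ :\ \nu(U_k)>0\ \mbox{ and }\int\dist\big(x,\lambda_k(\phi(x))\big)\,d\nu(x)<2^{-k}\Big\}.
$$
Every $\hat f_k$-invariant measure is the image under $\lambda_k$ of a $g$-invariant measure, which has full support since $g$ is minimal. Hence $\Inv(\hat f_k)\subset\cV_k$. Let $\kappa_k$ be the number given by lemma~\ref{lem.fill} for $\hat f_k$ and $\cV_k$. We put
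$$
\delta_{k+1}=\min(\delta_k/2,\ \kappa_k/23),
$$
and take for $f_{k+1}$ the model provided by this lemma for $\eta=\delta_{k+1}$.

We have $\dist(f_k,f_{k+1})\leq11\delta_k$. So the maps $f_k$, which are all homotopic to $f_0$, converge uniformly to a continuous map $f:M\to M$ with $\phi\circ f=g\circ\phi$. For every $k$,
$$
\dist(f,f_{k+1})\leq22\,\delta_{k+1}<\kappa_k,
\qquad\mbox{hence}\qquad
\Inv(f)\subset\cV_k .
$$
In particular every $f$-invariant measure has full support. The closure of any forward orbit carries an invariant measure, so it is equal to $M$. Thus $f$ is minimal.

Let $\nu\in\Inv(f)$. The integrals in the definition of the sets $\cV_k$ are summable, so $\lambda_k(\phi(x))$ tends to $x$ for $\nu$-almost every $x$. Define a Borel section $\lambda_\infty$ as the limit of $(\lambda_k)$ where this limit exists, and as $\sigma$ elsewhere. Then $x=\lambda_\infty(\phi(x))$ for $\nu$-almost every $x$. Hence $\nu$ is carried by $\lambda_\infty(B)$, and it is determined by the $g$-invariant measure $\phi_*\nu$. Proposition~\ref{prop.extension} is proved. \qed

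\part{Admissible maps to the circle}\label{B}

We now prove proposition~\ref{prop.circle}; there is no dynamics in this part. Let $n\geq3$ be the dimension of $M$, and $d=n-1$. When $M$ is closed, $\phi$ will be a circle-valued Morse function with connected fibres and no local extremum. Such functions are well known (see for example~\cite{GayKir}); we recall their construction because the boundary needs an extra step. We write $\Int X=X\setminus\partial X$ for a manifold $X$.

\subsubsection*{Step I: cutting the manifold}

Since $b_1(M)>0$, there is a smooth map $M\to\SS^1$ with non-zero degree on some loop in $\Int M$. Take a value which is regular for this map and for its restriction to $\partial M$. Some component $S$ of its preimage has non-zero intersection number with the loop. It is a connected two-sided hypersurface, with $\partial S=S\cap\partial M$, which does not separate $M$.

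We may assume that $S$ meets every component of $\partial M$. Indeed, if it misses one of them, join $S$ to this component by an embedded arc which avoids the loop and whose interior avoids $S\cup\partial M$. Replace a small disc of $S$ by a cylinder $\SS^{n-2}\times[0,1]$ surrounding the arc and ending on $\partial M$. The new hypersurface is still connected and two-sided, and the intersection number has not changed.

Cutting $M$ along $S$ yields a compact connected manifold $W$. Its boundary consists of two copies $S_-,S_+$ of $S$, and of a part $A$ coming from $\partial M$. Each component of $A$ meets $S_-$ or $S_+$. Let $F_-$ be the union of $S_-$ and of the components of $A$ which do not meet $S_+$. Let $F_+$ be the union of $S_+$ and of the other components, from which we remove a collar of the boundary disjoint from $S_+$. Then $F_-$ and $F_+$ are compact connected $(n-1)$-manifolds, $S_\pm\subset F_\pm$, and
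$$
\partial W=F_-\cup(\partial F_-\times[0,1])\cup F_+ .
$$
After adjusting the corners, $W$ is a smooth cobordism from $F_-$ to $F_+$, which is a product along its \emph{side} $\partial F_-\times[0,1]$. If $M$ is closed, the side is empty and $F_\pm=S_\pm$.

\subsubsection*{Step II: construction of the map $\phi$}

\paragraph{II.a. A Morse function.---}
We use the following standard result (\cite{Milnor}, theorems~4.8 and~8.1, whose proofs are not affected by a product side). Since $W$ is connected and $F_\pm$ are non-empty, there is a Morse function $h:W\to[0,1]$ such that
\begin{itemize}
\item[--] $h^{-1}(0)=F_-$, $h^{-1}(1)=F_+$, and $h$ is the second projection on the side;
\item[--] the critical points are interior, and none has index $0$ or $n$;
\item[--] the critical points lie on distinct levels, in non-decreasing order of index.
\end{itemize}

Let us check that every level set of $h$, deprived of its critical point if there is one, is connected. Start from $F_-$ and go up. Consider a critical point of index $k\leq n-2$, and assume that the level just below is connected. The attaching sphere has codimension $n-k\geq2$ in this level, so its complement is connected. The gradient flow identifies this complement with the critical level minus the critical point. It also identifies it with the complement of the belt sphere in the level just above, which is dense in that level since $k\geq1$. So both are connected. For the remaining critical points, of index $n-1$, we apply the same argument to $1-h$, going down from $F_+$. These sets stay connected when their boundary is removed.

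\paragraph{II.b. Closing up.---}
Endow $F_\pm$ with Riemannian metrics of diameter less than $1$, and let $u_\pm(x)$ be the distance from $x\in F_\pm$ to $S_\pm$. We attach to $W$, along $F_+$ and $F_-$, the collars of variable thickness
\begin{align*}
W_+&=\{(x,t)\in F_+\times\RR\ :\ 1\leq t\leq2-u_+(x)\},\\
W_-&=\{(x,t)\in F_-\times\RR\ :\ -1+u_-(x)\leq t\leq0\},
\end{align*}
and we extend $h$ by $h(x,t)=t$. There is a homeomorphism from $W_-\cup W\cup W_+$ to $W$ which sends $(x,2)$ to $x$ for $x\in S_+$, and $(x,-1)$ to $x$ for $x\in S_-$. So gluing $S_+\times\{2\}$ to $S_-\times\{-1\}$ gives back $M$, up to homeomorphism. The function $h$ induces a continuous map $\phi:M\to\RR/3\ZZ$. Let $\Omega$ be $\Int M$ minus the critical points of $h$; it is open and dense.

\subsubsection*{Step III: admissibility}

The pieces $W_+$ and $W_-$ are symmetric, so we only mention the first one.

\paragraph{Properties (A1) and (A2).---}
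For $1\leq t<2$, the fibre of $\Omega$ at height $t$ is
$$
\{x\in\Int F_+\ :\ u_+(x)<2-t\},
$$
and at height $2$ it is $\Int S$. In $W$, the function $h$ is a submersion away from the critical points. Hence every point of $\Omega$ lies in a box.

The open subset $\{u_+<2-t\}$ of $F_+$ is connected: it contains the connected set $S_+$, and a shortest path from each of its points to $S_+$. It stays connected when its boundary is removed. With II.a, this shows that all the fibres of $\Omega$ are connected and non-empty.

To get a section, cut the circle into finitely many arcs, each contained in the domain of a local section. Near a cutting point, fact~\ref{fact.path}, which only uses (A1), gives a family $\Gamma$ of vertical paths between the two adjacent sections. We pass from one to the other by $b\mapsto\Gamma(b,\tau(b))$, where $\tau$ increases continuously from $0$ to $1$.

\paragraph{Property (A3) in $W$.---}
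It suffices to treat points close to the side or to a critical point. The side has a collar whose segments lie in level sets of $h$, and we move inwards along these segments.

Near a critical point we use Morse coordinates $(v,w)$, in which $h$ is equal to $|w|^2-|v|^2$ plus a constant. Both $v$ and $w$ range over spaces of positive dimension. Let $r>0$ be small, and let $(v,w)\neq(0,0)$ lie in the ball of radius $r$. Increase $|v|^2$ and $|w|^2$ by the same amount, keeping the directions of $v$ and $w$ fixed; if one of them vanishes, choose its direction arbitrarily. This gives a vertical path inside the ball which ends on the sphere of radius $r$, and this sphere is a compact subset of $\Omega$.

\paragraph{Property (A3) in $W_+$.---}
Let $r>0$. Choose a finite $r$-dense set $Q\subset\Int F_+$, and a finite set $Q'\subset\Int S_+$ which is $r$-dense in $S_+$ for the length metric of $S_+$. The set
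$$
L=(Q'\times[1,2])\ \cup\ \{(p,t)\ :\ p\in Q,\ 1\leq t\leq2-r-u_+(p)\}
$$
is a compact subset of $\Omega$. Let $(x,t)\in\Omega\cap W_+$.
\begin{itemize}
\item[--] If $u_+(x)\leq2r$, follow a shortest path from $x$ to $S_+$, then a path of length at most $r$ in $S_+$ to a point of $Q'$.
\item[--] Otherwise, follow a shortest path towards $S_+$ for a length $2r$, then a path of length at most $r$ to a point $p\in Q$. Then $u_+(p)\leq u_+(x)-r$.
\end{itemize}
In both cases the path has length at most $3r$, and $u_+\leq u_+(x)$ along it. Placed at height $t$, it joins $(x,t)$ to $L$. Its ends are in $\Omega$, so we can push it slightly off $\partial F_+$ (off $\partial S_+$ if $t=2$) to make it vertical. Its diameter in $M$ tends to $0$ with $r$, uniformly in $(x,t)$.

Hence $\phi$ is admissible, and proposition~\ref{prop.circle} is proved. \qed

\end{document}
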